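# A note on list colouring and even holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gravier and Maffray conjectured that the choice number of a claw-free graph equals its chromatic number. We prove this for graphs with no even hole, and there claws may be allowed: every even-hole-free graph has choice number, and indeed Alon–Tarsi number, equal to its chromatic number. We reach the same conclusion for circular-arc graphs and for fuzzy circular interval graphs.

## 1 Introduction

Throughout, graphs are finite and non-null, with no loops or parallel edges, and colourings are proper. A chordless cycle on four or more vertices is a *hole*, and graphs without holes of even length are *even-hole-free*. Graphs without an induced $K_{1,3}$ are *claw-free*. We write $[k]$ for $\{1,\dots,k\}$, and $\chi(G)$ and $\omega(G)$ for the chromatic number and clique number of $G$. The *choice number* $\operatorname{ch}(G)$ is the least $k$ such that, whenever each vertex is given a list of $k$ colours, $G$ can be coloured from these lists. If $\operatorname{ch}(G)=\chi(G)$, then $G$ is *chromatic-choosable*.

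The choice number is unbounded even on bipartite graphs [8], and it is an old problem to decide which classes of graphs are chromatic-choosable. For classes defined by excluding induced subgraphs, the central conjecture is due to Gravier and Maffray [10]:

**1.1 Conjecture:** *Every claw-free graph is chromatic-choosable.*

For line graphs of multigraphs this is the list edge colouring conjecture, whose bipartite case is Galvin's theorem [9]. Conjecture 1.1 is known for graphs with no stable set of size three [11] and for powers of cycles [17]. A recent preprint of Mishra, Narayanan and Shankar [16] proves it for claw-free perfect graphs, which have no odd holes. We settle the case when there are no even holes, and our proof does not need claws to be excluded:

**1.2** *Every even-hole-free graph is chromatic-choosable.*

As far as we know, the best earlier bound for this class was $\operatorname{ch}(G)\le 2\omega(G)-1$. It follows from the theorem of Chudnovsky and Seymour [5] that an even-hole-free graph has a vertex whose neighbourhood is the union of two cliques. Our argument uses no decomposition theorem and needs no information about the value of $\chi(G)$.

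The hypothesis of 1.2 cannot be weakened by permitting even one even hole length. For every even $\ell\ge4$, two cycles of length $\ell$ sharing one vertex form a bipartite graph with choice number three [8]. In 5.1 we show that a precoloured version of 1.2 characterizes even-hole-free graphs.

Chudnovsky, Scott, Seymour and Spirkl [3] grow a ring of cliques around a hole in order to find a simplicial clique. Every vertex of such a ring is simplicial if one looks only forwards around the ring, and for graphs with an orientation of this kind we prove a polynomial identity that counts colourings. A doubled form of the identity gives 1.2. The identity itself leads to a second result (the two classes are defined in Section 3):

**1.3** *Circular-arc graphs and fuzzy circular interval graphs are chromatic-choosable.*

Fuzzy circular interval graphs are claw-free, and are one of the two outcomes of the structure theorem for quasi-line graphs [4]. They include all *inflations* of powers of cycles, that is, the graphs obtained from powers of cycles by substituting cliques for vertices. Kostochka and Woodall proved 1.1 for squares of inflated cycles of length at most eleven other than nine [13], and for total graphs of cycles with parallel edges [14]. Prowse and Woodall [17] proved it for all powers of cycles when the substituted cliques have equal size. These results are contained in 1.3, which has no restriction on lengths or sizes.

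We do not prove 1.1 in full. Our method bounds the Alon–Tarsi number, and this exceeds the chromatic number for the line graph of $K_{3,3}$.

## 2 A stronger statement

Here we state our main result, 2.2, and set up the algebra used to prove it.

Let $G$ be a graph, take a variable $x_v$ for each vertex $v$, and orient the edges. The *graph polynomial* of $G$ is
$$P_G(x)=\prod_{u\to v}(x_u-x_v).$$
Changing the orientation can only change its sign. The *Alon–Tarsi number* $\operatorname{AT}(G)$ is the least $k$ such that some monomial with all exponents at most $k-1$ has a non-zero coefficient in $P_G$. Alon and Tarsi [1] proved:

**2.1** *Every graph $G$ satisfies $\chi(G)\le \operatorname{ch}(G)\le \operatorname{AT}(G)$.*

Consequently 1.2 is implied by the following.

**2.2** *If $G$ is even-hole-free, then $\operatorname{AT}(G)=\chi(G)$.*

All our polynomials have rational coefficients. When an integer $k\geq 1$ and a set of variables have been specified, $\langle f\rangle$ denotes the coefficient in $f$ of the monomial in which every variable has exponent $k-1$.

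**2.3** *$\operatorname{AT}(G)\le k$ if and only if $\langle fP_G\rangle\ne0$ for some polynomial $f$, which may involve additional variables. In particular, deleting edges does not increase the Alon–Tarsi number.*

*Proof.* If $\langle fP_G\rangle\neq 0$, then some monomial of $P_G$ divides $\prod_v x_v^{k-1}$. Conversely, given such a monomial, let $f$ be the quotient. The last assertion follows because $P_H$ divides $P_G$ for every spanning subgraph $H$ of $G$. ∎

We compute $\langle f\rangle$ with the coefficient formula of Schauz [18], Lasoń [15], and Karasev and Petrov [12], whose short proof we recall. For $c\in[k]^N$ put
$$\Lambda(c)=\prod_{i=1}^N\ \prod_{j\in[k]\setminus\{c_i\}}(c_i-j).$$

**2.4** *If $f$ is a polynomial in $N$ variables with total degree at most $N(k-1)$, then*
$$\langle f\rangle=\sum_{c\in[k]^N}\frac{f(c)}{\Lambda(c)}.$$

*Proof.* By linearity we may take $f$ to be a monomial, and then the sum factors over the variables. By Lagrange interpolation, $\sum_{a\in[k]}a^s/\prod_{j\ne a}(a-j)$ is $0$ for $0\le s<k-1$ and is $1$ for $s=k-1$. By the degree bound, either all exponents of $f$ equal $k-1$, or one of them is smaller. In both cases the formula follows. ∎

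## 3 Rings of cliques

In [3], a hole of an even-hole-free claw-free graph is enlarged to a maximal cyclic sequence of disjoint cliques $K_1,\dots,K_t$, in which only consecutive cliques have edges between them. It is shown there that, for each $i$, the sets $N(v)\cap K_{i+1}$ with $v\in K_i$ form a chain under inclusion.

Given such a ring, order each $K_i$ so that these sets are non-decreasing. Direct the edges inside $K_i$ from earlier to later vertices, and direct the edges between $K_i$ and $K_{i+1}$ towards $K_{i+1}$. Then the out-neighbours of each vertex form a clique.

Let us call any orientation with this property *simplicial*. Graphs that have one were considered by Skrien [19], and are also known as 1-perfectly orientable graphs. Since the orientation may have directed cycles, it does not give a greedy colouring. Nevertheless:

**3.1** *If $G$ has a simplicial orientation, then $\operatorname{AT}(G)=\chi(G)$.*

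*Proof.* Let $G$ have $n$ vertices and $m$ edges, let $k=\chi(G)$, and define $P_G$ using the given orientation. For each vertex $v$, let $Q_v$ be the clique consisting of $v$ and its out-neighbours. Thus $|Q_v|\le k$.

Divide $\prod_{j\in[k]}(z-j)$ by $\prod_{u\in Q_v}(z-x_u)$, as polynomials in $z$, and let $g_v(z,x)$ be the quotient. The divisor is homogeneous and monic in $z$, so $g_v$ is a polynomial of total degree at most $k-|Q_v|$. Hence
$$F(x)=\prod_{v\in V(G)} g_v(x_v,x)$$
has degree at most $n(k-1)-m$.

Let $c:V(G)\to[k]$. If $c$ is not a colouring, then $P_G(c)=0$. If it is a colouring, then it is injective on each $Q_v$, and so at $x=c$ the divisions are exact. Therefore
$$F(c)=\prod_{v\in V(G)}\ \prod_{j\in[k]\setminus c(Q_v)}(c(v)-j),$$
and $F(c)P_G(c)=\Lambda(c)$. By 2.4, $\langle FP_G\rangle$ is the number of $k$-colourings of $G$, which is positive. Now 3.1 follows from 2.3 and 2.1. ∎

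To deduce all of 1.3 we need a second lemma. A *homogeneous pair of cliques* is a pair $(A,B)$ of disjoint cliques such that each vertex outside $A\cup B$ is adjacent to all or none of $A$, and to all or none of $B$. Below, a *matching* is a set of pairwise disjoint pairs in $A\times B$, which need not be edges. The *defect* of $(A,B)$ is the largest size of a matching of non-adjacent pairs.

**3.2** *Let $(A,B)$ be a homogeneous pair of cliques in $G$. If the edges between $A$ and $B$ are altered without changing the defect, then neither $\chi(G)$ nor $\operatorname{AT}(G)$ changes.*

*Proof.* We identify the vertices of $A\cup B$ with their variables, and write $D(A,B)=\prod_{a\in A,\,b\in B}(a-b)$. Let $r\ge 0$. A polynomial $g$, possibly involving other variables too, is *$(A,B,r)$-vanishing* if each of the following substitutions makes it identically zero:

- equating two variables of $A$;
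- equating two variables of $B$;
- equating the two variables in every pair of a matching of size $r+1$.

(1) *If $g$ is $(A,B,r)$-vanishing, then $g/D(A,B)$ is a sum of terms $h/\prod_{(a,b)\in M}(a-b)$, where $h$ is a polynomial and $M$ is a matching of size at most $r$.*

We prove this for arbitrary disjoint sets of variables $A,B$, by induction on $|A|$. The case $A=\emptyset$ is trivial. Choose $a\in A$, put $A'=A\setminus\{a\}$, and let $g_0$ be the quotient when $g$ is divided by $\prod_{b\in B}(a-b)$ as a polynomial in $a$. Division by a monic polynomial commutes with substitutions among the other variables, so $g_0$ is $(A',B,r)$-vanishing.

For $b\in B$, the first two vanishing conditions let us write
$$g|_{a=b}=g_b\prod_{a'\in A'}(a'-b)\prod_{b'\in B\setminus\{b\}}(b-b')$$
with $g_b$ a polynomial. If $r=0$, then $g_b=0$. If $r>0$, then $g_b$ is $(A',B\setminus\{b\},r-1)$-vanishing, because each of the relevant substitutions annihilates $g|_{a=b}$ and none of the displayed linear factors. Partial fractions in the variable $a$ give
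$$\frac{g}{D(A,B)}=\frac{g_0}{D(A',B)}+\sum_{b\in B}\frac1{a-b}\cdot\frac{g_b}{D(A',B\setminus\{b\})},$$
and (1) follows from the inductive hypothesis.

Now let $r$ be the defect of $(A,B)$. For a matching $M$ of size $r$, let $G_M$ be obtained from $G$ by making $M$ the set of non-adjacent pairs in $A\times B$. The graphs $G_M$ are all isomorphic, and $G$ is a spanning subgraph of one of them. It therefore suffices to show that their common chromatic number is at most $\chi(G)$, and that their common Alon–Tarsi number is at most $\operatorname{AT}(G)$.

In a colouring of $G$, the monochromatic pairs in $A\times B$ form a matching of size at most $r$. This extends to a matching $M$ of size $r$, and the colouring is also a colouring of $G_M$. That deals with the chromatic number.

Let $k=\operatorname{AT}(G)$, and choose a monomial $f$ with $\langle fP_G\rangle\neq0$. Orient the edges between $A$ and $B$ towards $B$, and orient the edges with exactly one end in $A\cup B$ away from $A\cup B$. Write $P_G=RW$, where $R$ is the product over the edges between $A$ and $B$.

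Let $\Gamma$ be the group of permutations of $A\cup B$ that preserve $A$. Since $(A,B)$ is a homogeneous pair of cliques, $\sigma(W)=\operatorname{sgn}(\sigma)W$ for each $\sigma\in\Gamma$. Put
$$g=\sum_{\sigma\in\Gamma}\operatorname{sgn}(\sigma)\,\sigma(fR).$$
As $\langle\cdot\rangle$ is invariant under $\Gamma$, we have $\langle gW\rangle=|\Gamma|\,\langle fP_G\rangle\ne0$.

The polynomial $g$ is alternating in $A$ and in $B$, and every matching of size $r+1$ contains an edge of $G$. Hence $g$ is $(A,B,r)$-vanishing. By (1), after extending each matching to one of size $r$, there are polynomials $h_M$ with
$$g=\sum_{|M|=r}h_M\prod_{(a,b)\in(A\times B)\setminus M}(a-b).$$
Thus $gW=\sum_M h_MP_{G_M}$, and $\langle h_MP_{G_M}\rangle\neq0$ for some $M$. By 2.3, $\operatorname{AT}(G_M)\le k$. That proves 3.2. ∎

An *arc* is a closed interval of a circle, with two distinct ends. A *circular-arc graph* is the intersection graph of a finite family of arcs. A graph $G$ is a *fuzzy circular interval graph* if its vertices can be placed at points of a circle (not necessarily distinct), and finitely many arcs can be chosen, no two with a common end, so that:

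- any two adjacent vertices lie in a common arc; and
- if two distinct non-adjacent vertices lie in a common arc, then they are at its two ends.

In view of 2.1, the next statement implies 1.3.

**3.3** *If $G$ is a circular-arc graph or a fuzzy circular interval graph, then $\operatorname{AT}(G)=\chi(G)$.*

*Proof.* Suppose first that $G$ is a circular-arc graph. Of two intersecting arcs, one contains the clockwise end of the other. So we may orient $G$ in such a way that, whenever $u\to v$, the arc of $v$ contains the clockwise end of the arc of $u$. This well-known orientation is simplicial, and 3.1 applies.

Now let $G$ be a fuzzy circular interval graph. Let $I$ be one of the arcs, running clockwise from $p$ to $q$, and let $A$ and $B$ be the sets of vertices at $p$ and $q$. No other arc ends at $p$ or $q$, so $(A,B)$ is a homogeneous pair of cliques; let $r$ be its defect. By 3.2 we may assume that the non-adjacent pairs in $A\times B$ are exactly those in $A_0\times B$, for some $A_0\subseteq A$ of size $r$. The pairs $(A,B)$ for different arcs are disjoint, so we may assume this for all arcs at once.

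For each $I$, move $A_0$ a very small distance anticlockwise. Then add an arc running clockwise from this new position to a point just before $q$. Now two vertices are adjacent if and only if they lie in a common arc.

Orient the edges so that, whenever $u\to v$, some arc contains the clockwise segment from $u$ to $v$ (a single point if their positions coincide). Among the arcs containing $u$, one that extends furthest clockwise from $u$ contains all out-neighbours of $u$. The orientation is therefore simplicial, and 3.3 follows from 3.1. ∎

## 4 The proof of the main result

An even-hole-free graph need not have a simplicial orientation. For example, two cycles of length five sharing one vertex form a triangle-free graph with more edges than vertices.

To see what to do instead, consider the number $F(c)$ in the proof of 3.1. For each pair of colours $i,j$, it has one factor $i-j$ or $j-i$ for each sink of the subgraph induced by these two colours. When that subgraph is a forest, this is one factor for each component, and the orientation serves only to choose the sign. We shall construct a polynomial that takes *both* factors for each component. This doubles the degree, and so we double the number of variables too.

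For stable sets $S,T$ of a graph, let $e(S,T)$ be the number of adjacent pairs $(u,v)\in S\times T$, and define
$$\kappa(S,T)=|S|+|T|-2|S\cap T|-e(S,T).$$
The absence of even holes is used only through the following fact.

**4.1** *If $S,T$ are stable sets of an even-hole-free graph, then $\kappa(S,T)\ge0$, with equality if and only if $S=T$.*

*Proof.* Let $H$ be the subgraph induced on $(S\setminus T)\cup(T\setminus S)$. If $u\in S$ and $v\in T$ are adjacent, then $u\notin T$ and $v\notin S$. Hence $H$ has $e(S,T)$ edges, and $\kappa(S,T)=|V(H)|-|E(H)|$. Since $H$ is bipartite, a shortest cycle in $H$ would be an even hole. So $H$ is a forest, and $\kappa(S,T)$ is the number of its components, which is zero only when $S=T$. ∎

The construction below borrows a device from algebraic geometry, where the diagonal of a product is represented by a top Chern class (see, for instance, [7]). No geometry is needed to check it. A different identity, relating the graph polynomial to a weighted sum over colourings, appears in [2].

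*Proof of 2.2.* Let $G$ have $n$ vertices and $m$ edges, let $k=\chi(G)$, write $P=P_G$, and put
$$d=n(k-1)-m.$$
Let $\mathcal C$ be the set of colourings $c:V(G)\to[k]$, so $\mathcal C\ne\emptyset$.

(1) *Let $c\in\mathcal C$ have colour classes $S_1,\dots,S_k$. Then*
$$\sum_{i<j}\kappa(S_i,S_j)=d\qquad\text{and}\qquad \left|\frac{\Lambda(c)}{P(c)}\right|=\prod_{i<j}(j-i)^{\kappa(S_i,S_j)}.$$
*In particular, $d\ge0$.*

For $i\neq j$ we have $\kappa(S_i,S_j)=|S_i|+|S_j|-e(S_i,S_j)$. Summing over $i<j$ counts each vertex $k-1$ times and subtracts each edge once, which gives the first equation. The second holds because
$$|\Lambda(c)|=\prod_{i<j}(j-i)^{|S_i|+|S_j|}\qquad\text{and}\qquad |P(c)|=\prod_{i<j}(j-i)^{e(S_i,S_j)}.$$
Finally, $d\geq 0$ by 4.1. That proves (1).

Take a second variable $y_v$ for each vertex $v$, and define a formal power series in $z$ by
$$
\begin{aligned}
R(x,y,z)={}&\prod_{v\in V(G)}\frac{\prod_{j\in[k]}\bigl(1+(x_v-j)z\bigr)\ \prod_{i\in[k]}\bigl(1+(i-y_v)z\bigr)}{\bigl(1+(x_v-y_v)z\bigr)^2}\\
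&\times\prod_{uv\in E(G)}\frac{1}{\bigl(1+(x_u-y_v)z\bigr)\bigl(1+(x_v-y_u)z\bigr)}.
\end{aligned}
$$
Let $F(x,y)$ be the coefficient of $z^{2d}$ in $R$. Every factor of $R$ has the form $(1+\lambda z)^{\pm1}$, where $\lambda$ has degree at most one in $x,y$. Hence $F$ is a polynomial of total degree at most $2d$.

(2) *Let $c,c'\in\mathcal C$ have colour classes $S_1,\dots,S_k$ and $T_1,\dots,T_k$ respectively. Then*
$$R(c,c',z)=\prod_{i,j\in[k]}\bigl(1+(i-j)z\bigr)^{\kappa(S_i,T_j)},$$
*and the exponents in this product sum to $2d$.*

After substituting $x=c$ and $y=c'$, each factor in the definition of $R$ reads $1+(i-j)z$ for an ordered pair $(i,j)$ of colours, possibly equal. Label the factor with this pair.

In the numerator, the label $(i,j)$ occurs once for each vertex of $S_i$ and once for each vertex of $T_j$. In the denominator, it occurs twice for each vertex of $S_i\cap T_j$, and once for each adjacent pair in $S_i\times T_j$. Its net exponent is therefore $\kappa(S_i,T_j)$. There are $2nk$ factors in the numerator and $2n+2m$ in the denominator, so the exponents sum to $2d$. That proves (2).

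(3) *Let $c,c'\in\mathcal C$. If $c\ne c'$, then $F(c,c')=0$. Moreover,*
$$F(c,c)=(-1)^d\left(\frac{\Lambda(c)}{P(c)}\right)^2.$$

By 4.1 all the exponents in (2) are non-negative. The factors with $i=j$ equal $1$, and so $R(c,c',z)$ is a polynomial in $z$ of degree
$$2d-\sum_{i\in[k]}\kappa(S_i,T_i).$$
If $c\ne c'$, then $S_i\ne T_i$ for some $i$. By 4.1 the degree is then less than $2d$, and so $F(c,c')=0$. If $c=c'$, the degree is $2d$, and the leading coefficient is
$$\prod_{i\ne j}(i-j)^{\kappa(S_i,S_j)}=\prod_{i<j}\bigl(-(j-i)^2\bigr)^{\kappa(S_i,S_j)}.$$
Together with (1), this proves (3).

The polynomial $P(x)P(y)F(x,y)$ has $2n$ variables and total degree at most $2m+2d=2n(k-1)$, so 2.4 applies to it. Since $P$ vanishes at every map $V(G)\to[k]$ that is not a colouring, (3) gives
$$\bigl\langle P(x)P(y)F(x,y)\bigr\rangle=\sum_{c,c'\in\mathcal C}\frac{P(c)P(c')F(c,c')}{\Lambda(c)\Lambda(c')}=(-1)^d\,|\mathcal C|\neq0.$$
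By 2.3, $\operatorname{AT}(G)\le k$, and by 2.1 equality holds. That proves 2.2, and with it 1.2. ∎

## 5 Two consequences

Gluing along cliques creates no new holes, and this lets us strengthen 1.2 to a statement that has a converse.

**5.1** *For a graph $G$, the following are equivalent.*

1. *$G$ is even-hole-free.*
2. *For every induced subgraph $H$ of $G$, every clique $K$ of $H$, and every assignment of lists of size $\chi(H)$ to the vertices in $V(H)\setminus K$, each colouring of $K$ extends to a colouring of $H$ that respects these lists.*

*Proof.* We take colours to be positive integers. Suppose that $G$ is even-hole-free. Let $H$, $K$ and lists $L(v)$ be as in the second statement, let $\phi$ be a colouring of $K$, and put $k=\chi(H)$.

For each injection $\psi:K\to[k]$, choose a permutation $\pi_\psi$ of the positive integers with $\pi_\psi\circ\phi=\psi$. Take a copy $H_\psi$ of $H$ in which each $v\notin K$ has the list $\pi_\psi(L(v))$. Identify all these copies along $K$, and give each vertex of $K$ the list $[k]$.

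The resulting graph is $k$-colourable. It is even-hole-free, because $K$ is a clique and so every hole lies in a single copy. By 1.2 it can be coloured from its lists. If this colouring restricts to $\psi$ on $K$, then applying $\pi_\psi^{-1}$ to the colours on $H_\psi$ gives the required extension of $\phi$.

Conversely, suppose that $G$ has a hole $H$ of even length $\ell$, with vertices $v_0,\dots,v_{\ell-1}$ in order. Let $K=\{v_0\}$, and colour $v_0$ with $1$. Give $v_1,\dots,v_{\ell-3}$ the list $\{1,2\}$, give $v_{\ell-2}$ the list $\{2,3\}$, and give $v_{\ell-1}$ the list $\{1,3\}$. In any extension, $v_{\ell-3}$ has colour $2$ and $v_{\ell-2}$ has colour $3$, which leaves no colour for $v_{\ell-1}$. That proves 5.1. ∎

The second consequence concerns colouring with sets. For a positive integer weighting $w$ of $V(G)$, a *$w$-colouring* assigns a set of $w(v)$ colours to each vertex $v$, so that adjacent vertices receive disjoint sets.

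**5.2** *Let $G$ be an even-hole-free graph, a circular-arc graph or a fuzzy circular interval graph. If $G$ has a $w$-colouring using at most $k$ colours in total, then it has a $w$-colouring from any lists of size $k$.*

*Proof.* Replace each vertex $v$ by a clique of $w(v)$ copies, all with the list of $v$. The new graph is $k$-colourable. It belongs to the same class as $G$: a hole cannot contain two copies of one vertex, and in the other two classes the copies can be given the same arc or the same position. Now apply 1.2 or 1.3. ∎

A graph is *$(a:b)$-choosable* if it has a $w$-colouring with $w\equiv b$ from any lists of size $a$. Erdős, Rubin and Taylor [8] asked whether every $(a:b)$-choosable graph is $(ta:tb)$-choosable for all integers $t\ge1$. This is false in general [6], but by 5.2 it is true in all three of our classes.

## References

[1] N. Alon and M. Tarsi, Colorings and orientations of graphs, *Combinatorica* 12 (1992), 125–134.

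[2] N. Alon and M. Tarsi, A note on graph colorings and graph polynomials, *J. Combin. Theory Ser. B* 70 (1997), 197–201.

[3] M. Chudnovsky, A. Scott, P. Seymour and S. Spirkl, A note on simplicial cliques, *Discrete Math.* 344 (2021), 112470.

[4] M. Chudnovsky and P. Seymour, Claw-free graphs. VII. Quasi-line graphs, *J. Combin. Theory Ser. B* 102 (2012), 1267–1294.

[5] M. Chudnovsky and P. Seymour, Even-hole-free graphs still have bisimplicial vertices, *J. Combin. Theory Ser. B* 161 (2023), 331–381.

[6] Z. Dvořák, X. Hu and J.-S. Sereni, A 4-choosable graph that is not (8:2)-choosable, *Advances in Combinatorics* 2019:5.

[7] G. Ellingsrud and S. A. Strømme, Towards the Chow ring of the Hilbert scheme of $\mathbb P^2$, *J. Reine Angew. Math.* 441 (1993), 33–44.

[8] P. Erdős, A. L. Rubin and H. Taylor, Choosability in graphs, *Congr. Numer.* 26 (1980), 125–157.

[9] F. Galvin, The list chromatic index of a bipartite multigraph, *J. Combin. Theory Ser. B* 63 (1995), 153–158.

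[10] S. Gravier and F. Maffray, Choice number of 3-colorable elementary graphs, *Discrete Math.* 165/166 (1997), 353–358.

[11] S. Gravier and F. Maffray, Graphs whose choice number is equal to their chromatic number, *J. Graph Theory* 27 (1998), 87–97.

[12] R. N. Karasev and F. V. Petrov, Partitions of nonzero elements of a finite field into pairs, *Israel J. Math.* 192 (2012), 143–156.

[13] A. V. Kostochka and D. R. Woodall, Choosability conjectures and multicircuits, *Discrete Math.* 240 (2001), 123–143.

[14] A. V. Kostochka and D. R. Woodall, Total choosability of multicircuits I and II, *J. Graph Theory* 40 (2002), 26–43 and 44–67.

[15] M. Lasoń, A generalization of Combinatorial Nullstellensatz, *Electron. J. Combin.* 17 (2010), N32.

[16] S. Mishra, N. Narayanan and U. Shankar, Claw-free perfect graphs are chromatic-choosable, arXiv:2611.01068 (2026).

[17] A. Prowse and D. R. Woodall, Choosability of powers of circuits, *Graphs Combin.* 19 (2003), 137–144.

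[18] U. Schauz, Algebraically solvable problems: describing polynomials as equivalent to explicit solutions, *Electron. J. Combin.* 15 (2008), R10.

[19] D. J. Skrien, A relationship between triangulated graphs, comparability graphs, proper interval graphs, proper circular-arc graphs, and nested interval graphs, *J. Graph Theory* 6 (1982), 309–316.
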